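# An essential spectral gap for every convex cocompact complex hyperbolic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex cocompact complex hyperbolic manifold of infinite volume has an essential spectral gap with a polynomial resolvent bound. Cunningham proved this when the limit set contains no complex circle and left the general case open. Under his hypothesis we also improve his resolvent exponent.

## 1. Results

Let $\mathbb X=\mathbb{CH}^n$, $n\ge2$, with curvatures in $[-4,-1]$ and boundary sphere $B$. Let $M=\Gamma\backslash\mathbb X$, $\Gamma\ne1$, be a convex cocompact manifold of infinite volume, with limit set $\Lambda$. Let $R(\lambda)=(-\Delta-n^2-\lambda^2)^{-1}$ be the meromorphically continued resolvent. An *essential spectral gap* is a half-plane $\operatorname{Im}\lambda\ge-\beta$, $\beta>0$, containing only finitely many poles.

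**Previous results.** If the critical exponent is less than $n$, a gap follows from convergence of the Poincaré series, as in the work of Patterson and Sullivan. Bourgain and Dyatlov [BD] proved a gap for all convex cocompact hyperbolic surfaces. Tao [T], using Cohen's fractal uncertainty principle [Co], treated real hyperbolic manifolds whose limit set contains no circle.

In the complex case the best result I know is Cunningham's [Cu]. If $\Lambda$ contains no complex circle, there is a gap, and in it
$$\|\chi R(\lambda)\chi\|\le C|\lambda|^{-1+\frac23\max(0,-\operatorname{Im}\lambda)+\varepsilon}.$$
(He uses holomorphic curvature $-1$, so his exponent reads $4/3$.) He notes that complex Fuchsian groups can be handled by separation of variables, and states the remaining case as an open question.

**Theorem 1.** *For every such $M$ there are $\beta,A,C_0>0$ such that $R(\lambda)$ has no poles in $\{|\operatorname{Re}\lambda|\ge C_0,\ \operatorname{Im}\lambda\ge-\beta\}$. In this region, for every $\chi\in C_c^\infty(M)$,*
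$$\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C_\chi|\lambda|^{-1+A\max(0,-\operatorname{Im}\lambda)}\log|\lambda|.$$

**Theorem 2.** *If $\Lambda$ contains no complex circle, Theorem 1 holds with any $A>1/2$, with $\beta$ and $C_0$ depending on $A$.*

In Cunningham's normalization, Theorem 2 replaces $4/3$ by any number greater than $1$. The constants in Theorem 1 are not explicit.

**Outline.** Put $h=1/\operatorname{Re}\lambda$ and $T=\frac12\log(1/h)$. As in [DJé, ADM, Cu], we use uncertainty in the fast direction, which pairs time $t$ with time $t-T$. Complex circles destroy porosity while a geodesic stays near a complex totally geodesic subspace.

The new observation is that prescribing the length of such a stay restores porosity. It does so for the forward endpoint during the first half of the stay, and for the backward endpoint during the second half. This gives decay unless the stays fill almost all of the time and are almost $T$-periodic. In that case the volume bound in the fast direction is exactly critical, and we gain from the curvature of spheres in the slow directions.

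The reduction to the boundary follows an idea of Dyatlov and Zahl [DZ]. The band-limited cutoffs and the linearization of the phase follow [BD].

## 2. Quoted results

**(Q1) Lee and Oh [LO].** In a geometrically finite rank one manifold of infinite volume, the maximal totally geodesic submanifolds of dimension at least two contained in the convex core are properly immersed and finite in number.

Let $\mathcal P$ be the family of lifts of those that are complex. A totally geodesic subspace of $\mathbb X$ is complex or totally real. Hence every complex circle in $\Lambda$ lies in $\partial P$ for some $P\in\mathcal P$. Each $P$ is a proper subspace, since $\Lambda\neq B$. By compactness of the core, at most $m_0=m_0(\Gamma)$ members of $\mathcal P$ meet any ball of radius $2$. Thus $O(e^{2nr})$ members meet any ball of radius $r$.

**(Q2) Beurling's gap theorem [K, Ch. VII].** Suppose a finite complex measure on $\mathbb R$ vanishes on disjoint intervals $(a_j,b_j)$, where $0<a_j\to\infty$ and $\sum(b_j/a_j-1)^2=\infty$. If its Fourier transform vanishes on an interval, the measure is zero. The same holds for tempered distributions: convolve with $\varphi$ and multiply by $\hat\varphi$, where $\varphi\in C_c^\infty$ is an approximate identity.

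**(Q3) The Helgason transform [H].** Fix $o\in\mathbb X$. In the Hermitian model of §4, represent $\zeta\in B$ by a null vector with $|\langle\zeta,o\rangle|=1$. Put
$$\hat u(\mu,\zeta)=\int u(m)|\langle m,\zeta\rangle|^{-n+i\mu}\,dm.$$
For either sign, $u\mapsto\hat u(\pm\mu,\zeta)$ is unitary onto $L^2(\mathbb R_+\times B,|\mathbf c(\mu)|^{-2}d\mu\,d\zeta)$. It turns $D=\sqrt{-\Delta-n^2}$ into multiplication by $\mu$. The density $|\mathbf c|^{-2}$ is a symbol of order $2n-1$. The two transforms are related by the unitary Knapp–Stein operator. Its kernel off the diagonal is $c_\mu|\langle\zeta,\zeta'\rangle|^{-n+i\mu}$, with $|c_\mu|\asymp\mu^{n-1/2}$ for $\mu\ge1$.

**(Q4) Estimates at infinity [Cu, §3.1 and Lemmas 3.8, 3.9], based on work of Quan.** Fix a large compact $M_0\subset M$. Let $\lambda=h^{-1}+i\nu$ with $|\nu|\le1/8$. There is a Fredholm family $\mathbf P:\mathcal H_1\to\mathcal H_2$ on a compact extension of $M$, with meromorphic inverse, which equals $h^2(-\Delta-n^2-\lambda^2)$ near $M_0$. Here $\mathcal H_1\subset L^2$ and $H_h^s\subset\mathcal H_2\subset H_h^{-1}$ for some $s$. The poles of $R$ are among those of $\mathbf P^{-1}$, and $\chi R\chi=h^2\chi\mathbf P^{-1}\chi$ for $\chi$ supported in $M_0$. For $u\in\mathcal H_1$ and small $h$,
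$$\|A_1u\|\le Ch^{-1}\|\mathbf Pu\|_{\mathcal H_2}+O(h^\infty)\|u\|_{\mathcal H_1},\qquad
\|u\|_{\mathcal H_1}\le Ch^{-1}\|\mathbf Pu\|_{\mathcal H_2}+C\|A_2u\|.\tag{2.1}$$
Here $A_1\in\Psi_h^0$ is any operator microlocalized over $M_0$ away from the backward trapped unit covectors. The operator $A_2\in\Psi_h^0$ is any operator elliptic on the trapped unit covectors.

## 3. Fourier estimates

For Borel sets $X,Y\subset\mathbb R^d$ put $\|X|Y\|=\|1_X(x)1_Y(hD_x)\|$. This quantity is symmetric and is unchanged by translating either set. We have
$$1_X\le\sum c_i1_{X_i},\quad c_i\ge0\quad\Longrightarrow\quad\|X|Y\|^2\le\sum c_i\|X_i|Y\|^2.\tag{3.1}$$
In dimension one, $\|X|Y\|^2\le h^{-1}|X||Y|$. Applying this on parallel lines gives
$$Y\subset\{|e\cdot y-c|\le r\}\quad\Longrightarrow\quad\|X|Y\|^2\le h^{-1}r\sup_x|\{t:x+te\in X\}|.\tag{3.2}$$
Write $X_r=X+\prod[-r_i,r_i]$. Here $r$ is a number or a vector, and operations on vectors are coordinatewise.

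**Lemma 3.** *The following hold with $C=C(d)$.*

*(a) If $rr'\le h$, then $\|X_r|Y_{r'}\|\le C\sup\|(X\cap Q)_r|(Y\cap Q')_{r'}\|$. The supremum is over boxes $Q,Q'$ with sides $h/r'$ and $h/r$.*

*(b) If $R_1\ge r_1\ge R_2\ge\dots\ge R_l\ge r_l$, then $\|X_{r_l}|Y_{h/R_1}\|\le\prod_j\big(C\|X_{r_j}|Y_{h/R_j}\|\big)$.*

*Proof.* Convolve $1_{X_{2r}}$ with a nonnegative band-limited Schwartz function at scale $r$. This gives a function $w_r$ with semiclassical spectrum in $\{0\}_{h/r}$ and
$$1_{X_r}\le w_r\le C\sum_{k\in\mathbb Z^d}\langle k\rangle^{-d-1}1_{X_r+kr}.$$

For (a), split $f=\sum f_{Q'}$ into frequency boxes of side $h/r$. Only neighboring boxes interact in $\int w_r|f|^2$. So this integral is at most $C\sum\int w_r|f_{Q'}|^2$. This localizes $Y$, and the symmetric argument then localizes $X$.

For (b), let $R\ge\rho\ge r$ and let $f$ have spectrum in $Y_{h/R}$. Then $w_\rho f$ has spectrum in $Y_{2h/\rho}$, so
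$$\|1_{X_r}f\|\le C\|X_r|Y_{h/\rho}\|\,\|w_\rho f\|\le C\|X_r|Y_{h/\rho}\|\,\|X_\rho|Y_{h/R}\|\,\|f\|.$$
Iterate, bounding the unwanted factors by $1$. ∎

Say that $X\subset\mathbb R$ has a *$\nu$-hole at $(x,r)$* if $[x-r,x+r]\setminus X$ contains an open interval of length $\nu r$. In the next lemma the exceptional scales may depend on the point. It is also important that $\epsilon$ need not be small in terms of $\nu$.

**Lemma 4.** *Let $\nu,\epsilon\in(0,1)$, let $m\ge m(\nu,\epsilon)$, and let $R>0$. Suppose that for each $x\in X$ and $y\in Y$:*

- *$X$ has a $\nu$-hole at $(x,Re^{-j})$ for all but $\epsilon m$ of $j=1,\dots,m$;*
- *$Y$ has a $\nu$-hole at $(y,he^j/R)$ for all but $\epsilon m$ of $j=1,\dots,m$.*

*Then $\|X|Y\|\le7\sqrt\epsilon$.*

*Proof.* Rescale so that $h=R=1$. Suppose the lemma fails along a sequence $m\to\infty$. Take $f$ with $\|f\|=\|\hat f\|=1$, $\hat f=0$ off $Y$, and $\|1_Xf\|^2>49\epsilon$.

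Let $X^j$ be the set of $x\in X$ with no hole at index $j$. Let $Y^j$ be the set of $y\in Y$ such that, for some $k$, more than half of the indices $j,\dots,j+k\le m$ have no hole. By the one-sided maximal inequality, each $y$ lies in at most $2\epsilon m$ of the sets $Y^j$. Put $a=e^{\sqrt m}$. The shells $X_{ae^{-j}}\setminus X_{e^{-j}/a}$ overlap $O(\sqrt m)$ times. Hence some $j\in[m/4,3m/4]$ satisfies
$$\|1_{X^j}f\|^2+\|1_{Y^j}\hat f\|^2\le20\epsilon,$$
while $f$ has mass $o(1)$ on the $j$th shell. Rescale so that $e^{-j}$ becomes $1$.

Let $\phi$ be the convolution of $1_{X_{a/2}}$ with a band-limited Schwartz probability density at scale $\sqrt a$. Put $u=1_{X_{1/a}}f$ and $u'=\phi f$. Then $\|u-u'\|\to0$, and $\hat u'$ is supported within $o(1)$ of $Y$. The mass of $u$ on $X\setminus X^j$ is at least $29\epsilon$. The mass of $\hat u'$ outside $(Y\setminus Y^j)_1$ is at most $20\epsilon$.

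Let $V$ be the isometric Gaussian short-time Fourier transform. The marginals of $|Vu|^2$ are Gaussian convolutions of $|u|^2$ and $|\hat u|^2$. So for some $\rho=\rho(\epsilon)$ and large $m$,
$$\int_{\mathcal G}|Vu|^2\ge\epsilon,\qquad\mathcal G=(X\setminus X^j)_\rho\times(Y\setminus Y^j)_\rho.$$
Let $w$ be the probability density on $\mathbb R^2$ proportional to $\langle\cdot\rangle^{-3}$. Put
$$W=w*\big(|Vu|^2+\|u-u'\|^{-2}|V(u-u')|^2\big),$$
omitting the last term if $u=u'$. Since $\int W\le2$, at some point of $\mathcal G$ we have $0<W\le2\epsilon^{-1}|Vu|^2$.

Translate and modulate this point to the origin, and divide $u,u'$ by $Vu(0)$. Now $Vu(0)=1$, $\int w|Vu|^2\le2/\epsilon$, and $\int w|V(u-u')|^2\to0$. Along a subsequence, $u$ and $u'$ therefore converge to the same tempered distribution $u_\infty\ne0$.

By the definition of $X^j$, the limit $u_\infty$ vanishes on an interval. By the definition of $Y^j$ and a diagonal argument, for infinitely many $i$ the distribution $\hat u_\infty$ vanishes on an interval of length $\nu e^i/2$ in $[-2e^i,2e^i]$. Infinitely many of these contain disjoint subintervals on one half-line whose endpoints have ratio bounded away from $1$. This contradicts (Q2). ∎

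## 4. Stays

Realize $\mathbb X$ as the negative lines in $\mathbb C\oplus\mathbb C^{n-1}\oplus\mathbb C$ for the form
$$\langle v,v'\rangle=v_1\cdot\bar v_1'-\tfrac12(v_0\bar v_2'+v_2\bar v_0').$$
Points are normalized by $\langle m,m\rangle=-1$, so $\cosh d(m,m')=|\langle m,m'\rangle|$. Put $e_+=(1,0,0)$, $e_-=(0,0,1)$ and $o=e_++e_-$. For $x=(z,s)$ and $y=(w,r)$ in $\mathbb C^{n-1}\times\mathbb R$, put
$$\xi(x)=(1,z,|z|^2+is),\qquad\xi'(y)=(|w|^2+ir,w,1).$$
We call $z,w$ *horizontal* and $s,r$ *vertical*.

Each $g\in U(n,1)$ gives boundary charts $g\xi$, $g\xi'$ and geodesics
$$c_x(t)=g(e^t\xi(x)+e^{-t}e_-),\qquad c'_y(t)=g(e^te_++e^{-t}\xi'(y)).$$
Every statement about $c_x$ has a time-reversed version for $c'_y$.

The Cygan metric is given by $d_H(x,x')^2=\big||z-z'|^2+i(s-s'-2\operatorname{Im}z\cdot\bar z')\big|$. It satisfies
$$\cosh d(c_x(t),c_{x'}(t))\asymp1+e^{2t}d_H(x,x')^2,\tag{4.1}$$
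$$d_H(x,x')^2=|s-s'|+O\big((|z|+|z'|)|z-z'|\big).\tag{4.2}$$
Changing $g$ by a Heisenberg translation and a dilation moves any $(x,t)$ to $(0,0)$. We call this *recentering*. It multiplies $d_H$ and horizontal distances by $e^t$. For bounded $g$ and $x$, the metric $d_H$ is comparable to the *visual* distance $|\langle\zeta,\zeta'\rangle|^{1/2}$, and the Euclidean distance is comparable to the *round* distance on $B$.

For $P\in\mathcal P$, let $\pi_P$ be the orthogonal projection onto the positive definite space $P^\perp$. For a geodesic $c(t)=e^t\xi_++e^{-t}\xi_-$, put
$$a=\log\|\pi_P\xi_-\|,\qquad b=-\log\|\pi_P\xi_+\|.$$
If $a\le b$, we call $[a,b]$ the *stay* of $c$ at $P$. On it, $\sinh d(c(t),P)=\|\pi_Pc(t)\|\le2$. So each time lies in at most $m_0$ stays. The *height* of $c$ at time $t$ is $\sup_P\min(t-a,b-t)$.

**Lemma 5.**

*(a) Let $c,\tilde c$ be within distance $R$ on an interval $I$. Intersect the stay of $c$ at $P$ with $I$ and shorten it by $C(R)$ at each end. The result lies in the stay of $\tilde c$ at $P$.*

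*(b) Fix $g$ and $P$. The number $a$ for $c_x$ is independent of $x$; assume it is finite. If the stays of $c_x$ and $c_{x'}$ at $P$ contain $[a,b]$, then*
$$d_H(x,x')^2\le e^{-a}(2e^{-b}+3|z-z'|).\tag{4.3}$$
*Moreover, $z$ is within $2e^{-b}$ of a sphere of radius $e^{-a}/2$ that depends only on $g$ and $P$.*

*(c) For all $R,L$ there is $\nu>0$ with the following property. Suppose $d(go,\Gamma o)\le R$ and $c_0$ has height at most $L$ at time $0$. Then some point $(0,s)$ with $|s|\le1/\nu$ has Cygan distance at least $\nu$ from $g^{-1}\Lambda$.*

*Proof.* (a) If $\pi_P\tilde c$ is bounded at times $t'$ and $t''\ge t'+1$, solve the two linear equations. They bound $e^{t''}\pi_P\tilde\xi_+$ and $e^{-t'}\pi_P\tilde\xi_-$.

(b) Let $gv$ be the unit vector in the direction of $\pi_Pge_-$. Then
$$\langle\xi(x),v\rangle=-\tfrac12\bar v_2+z\cdot\bar v_1+\kappa(|z|^2+is),\qquad\kappa=-\tfrac12\bar v_0,\quad|\kappa|=e^a.\tag{4.4}$$
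This has modulus at most $e^{-b}$. Divide by $\kappa$ and take real parts. Using $|v_1|^2=1+\operatorname{Re}v_0\bar v_2$, we get
$$\big||z-v_1/v_0|^2-e^{-2a}/4\big|\le e^{-a-b}.$$
This gives the sphere. For (4.3), translate so that $x=0$. Then $|v_1|^2\le1+4e^{a-b}\le5$. Subtract the values of (4.4) at $x'$ and $0$.

(c) These $g$ form a compact set modulo $\Gamma$, because height is lower semicontinuous. The points $g\xi(0,s)$ and $ge_-$ form a complex circle. If it lay in $\Lambda$, it would lie in some $\partial P$, and the height would be infinite. The claim follows by compactness. ∎

## 5. The propagator

Let $K$ be a large multiple of $10$ depending only on $\Gamma$. Put
$$\delta=K^{-1/3},\quad\eta=K^{-3},\quad T=\tfrac12\log(1/h),\quad T_0=\eta^4T,\quad N=K\eta^{-4}.$$
In §§5–8, constants in $O(\cdot)$ depend only on $\Gamma$, except in error terms that are powers of $h$. Constants $C$ may also depend on $K$ and on the cutoffs. They do not depend on the parameters $\epsilon,L,J$ of §6. We take $h$ small last.

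Fix a probability density $\phi\in C_c^\infty(-1,1)$ and set
$$\omega(\mu)=\sum_\pm\int\phi(t-T_0)e^{-it(\pm\mu-1/h)}dt,\qquad U=\omega(D).$$
The kernel of $U$ is supported at distances at most $T_0+1$. Its periodization is the corresponding operator $U_M=\omega(D_M)$ on $M$.

**Proposition 6.** *Let $\chi_0,\dots,\chi_N$ be squares of real functions in $C_c^\infty(M)$. For some $\beta_0>0$,*
$$\|\chi_NU_M\chi_{N-1}\cdots U_M\chi_0\|=O(h^{\beta_0}).$$

The proof occupies §§5–8.

### Words

Write the lift of $\chi_k$ as $\sum_\gamma\psi_k^2\circ\gamma$, with real $\psi_k\in C_c^\infty(\mathbb X)$. Let $\Theta=1_{[1/2,2]}(hD)$ and $\mathsf Q_k=\Theta\psi_k\Theta$. Let $\Gamma_*=\{\gamma:d(o,\gamma o)\le T_0+C\}$; this set has polynomial size in $1/h$. For $\mathcal E=\mathcal E_1\times\dots\times\mathcal E_N\subset\Gamma_*^N$ define
$$\mathsf T(\mathcal E)=\mathsf T_N\cdots\mathsf T_1,\qquad\mathsf T_k=\sum_{\gamma\in\mathcal E_k}\mathsf Q_k\gamma^{-1}U\mathsf Q_{k-1}.$$
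Since $U$ is microlocalized at $hD=1$, the factors $\Theta$ change each term by $O(h^\infty)$. By unfolding, it suffices to bound $\mathsf T(\Gamma_*^N)$.

For $E\subset B$, let $\Pi^\pm(E)$ be multiplication by $1_E$ in the two representations of (Q3). These orthogonal projections are equivariant and commute with $D$. Put $\varsigma=he^{T_0/2}$. For $\mathsf Q=\Theta\psi\Theta$ with fixed $\psi\in C_c^\infty$,
$$\Pi^\pm(E)\mathsf Q\Pi^\pm(E')=O(h^\infty)\quad\text{if }E,E'\text{ have round distance}\ge\varsigma.\tag{5.1}$$
Indeed, the kernel is an integral over $\operatorname{supp}\psi$. Its phase has gradient comparable to $|\mu-\mu'|+h^{-1}|\zeta-\zeta'|$, and its higher derivatives are bounded by multiples of the same quantity. Integrate by parts. In the same way, $\Pi^+(E)\mathsf Q\Pi^-(E')=O(h^\infty)$ if $E\cup E'$ has diameter at most $1/C$.

Let the *shadow* $\mathrm{Sh}_\gamma$ consist of the $\zeta$ whose ray from $o$ is within $C$ of $\gamma o$ at time $T_0$. In the Helgason formula for the kernel of $U\Pi^+(E)$ at $(m',m)$, the $\mu$-integral is $O(h^\infty)$ unless
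$$\big|\log|\langle m,\zeta\rangle|-\log|\langle m',\zeta\rangle|-T_0\big|\le2.$$
For $m$ near $o$, $m'$ near $\gamma o$ and $\gamma\in\Gamma_*$, this forces $\zeta\in\mathrm{Sh}_\gamma$. So we may insert $\Pi^+(\mathrm{Sh}_\gamma)$ next to $U$ in the $\gamma$-term. We may also restrict $\Gamma_*$ to $|d(o,\gamma o)-T_0|\le C$.

Let $\mathrm{Sh}'_\gamma$ be defined with $C+1$ in place of $C$. It contains the $C\varsigma$-neighborhood of $\mathrm{Sh}_\gamma$. By (5.1) and symmetry, the $\gamma$-term is unchanged modulo $O(h^\infty)$ by $\Pi^+(\mathrm{Sh}'_\gamma)$ on the right and $\Pi^-(\mathrm{Sh}'_{\gamma^{-1}})$ on the left. The shadows have bounded overlap. Hence $\|\mathsf T_k\|\le C$ for every $\mathcal E_k$.

Say that $\mathsf A$ is *carried by $E$* if $\mathsf A=\mathsf A\Pi^+(E_{C\varsigma})+O(h^\infty)$, where $E_{C\varsigma}$ is the round neighborhood. Near $\gamma^{-1}\mathrm{Sh}'_\gamma$, the map $\gamma$ contracts the round metric. So (5.1) gives
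$$\mathsf A\text{ carried by }E\quad\Longrightarrow\quad\mathsf A\mathsf T_k\text{ carried by }\bigcup_{\gamma\in\mathcal E_k}(\mathrm{Sh}'_\gamma\cap\gamma E).\tag{5.2}$$
Starting from $B$, we obtain a set $E_k$ carrying $\mathsf T_N\cdots\mathsf T_{k+1}$. Symmetrically, a set $E_k'$ carries $\mathsf T_k\cdots\mathsf T_1$ on the left, with respect to $\Pi^-$. A factor $\mathsf Q$ with a larger cutoff may be inserted next to any $\mathsf T_k$. Thus the next lemma bounds $\mathsf T(\mathcal E)$ by *cutting* it at any *junction* $kT_0$.

### Linearization

**Lemma 7.** *Let $0<p,p'\le2T-2T_0$ and $2T\le p+p'\le3T-2T_0$. Then*
$$\|\Pi^+(E_{C\varsigma})\mathsf Q\Pi^-(E'_{C\varsigma})\|\le C\sup\|X_{e^{-p}}\,|\,\sigma(Y_{e^{-p'}})\|+O(h^\infty).$$
*The supremum is over $g$ in a fixed compact set with $ge_+\in E$ and $ge_-\in E'$, and over dilations $\sigma(w,r)=\theta(-2w,r)$ with $\theta\in[1/2,2]$. Here*
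$$X=\{x:\ |x|\le Ce^{p'-2T+T_0},\ g\xi(x)\in E\},\qquad Y=\{y:\ |y|\le Ce^{p-2T+T_0},\ g\xi'(y)\in E'\}.$$

*Proof.* Cut $B$ into boundedly many small patches. Nearby pairs of patches contribute $O(h^\infty)$. For a separated pair, (5.1) lets us drop $\mathsf Q$ after enlarging one set by $\varsigma$. It remains to bound the Knapp–Stein operator between the two sets, for $\mu=\theta/h$.

In the charts of $g$, its kernel is $c_\mu e^{(-n+i\mu)\Phi}$ times bounded functions of $x$ and of $y$, where
$$\Phi=\log\big|1-2z\cdot\bar w+(|z|^2+is)(|w|^2-ir)\big|=sr-2\operatorname{Re}z\cdot\bar w+O(|x|^2|y|^2).$$
In particular the mixed Hessian is nondegenerate.

Majorize the two sets by smooth cutoffs at scales $e^{-p}$ and $e^{-p'}$. Partition these cutoffs smoothly into pieces of diameters $\varrho=e^{p'-2T+T_0}$ and $\varrho'=e^{p-2T+T_0}$. Call the resulting operators $S_{ij}$.

The product $S_{ij}^*S_{i'j'}$ vanishes unless $i,i'$ are neighbors. It is $O(h^\infty)$ unless $j,j'$ are neighbors, since each integration by parts gains $he^p/\varrho'=e^{-T_0}$. The symmetric statement holds for $S_{ij}S_{i'j'}^*$. By Cotlar–Stein, it suffices to bound one piece.

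Choose $g$ with $ge_+\in E$ and $ge_-\in E'$ within $C\varrho$ and $C\varrho'$ of that piece. We have $(\varrho\varrho')^2\le h$. So after rescaling to unit balls, $\mu$ times the remainder in $\Phi$ is bounded in $C^\infty$. Expanding the resulting smooth factor in a Fourier series removes it at bounded cost. ∎

The dilation $\sigma$ changes horizontal and vertical lengths by bounded factors. It affects none of the estimates below, and we suppress it.

Call a geodesic $c$ *admissible* for $\mathcal E$ if there are $\gamma_0\in\Gamma$ and $\gamma_j\in\mathcal E_j$ with
$$d(c(jT_0),\gamma_0\gamma_1\cdots\gamma_jo)\le R_1\qquad(0\le j\le N).$$
When we cut at a junction, we shift time so that the junction is at $0$. Put
$$\mathcal X=\{x:c_x\text{ is admissible}\},\qquad\mathcal Y=\{y:c'_y\text{ is admissible}\}.$$
Asymptotic rays do not move apart. Hence the ray from $o$ to a point of $E_k$ is within $C$ of $\gamma_{k+1}\cdots\gamma_{k+j}o$ at time $jT_0$, for a suitable word. The reversed statement holds for $E'_k$. Since $\mathcal E$ is a product set, the sets in Lemma 7 satisfy $X\subset\mathcal X$ and $Y\subset\mathcal Y$ when $R_1$ is a large constant. We fix $R_1$ ten times larger than this requires.

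Admissible geodesics remain within $C$ of the convex hull of $\Lambda$. By (4.1), each $x\in\mathcal X$ is therefore within Cygan distance $Ce^{-t}$ of $g^{-1}\Lambda$, for all $t$ up to the final time.

## 6. Patterns

Fix a small $\epsilon>0$, to be chosen in §7. Choose $L_1=1<J_1<L_2<J_2<\cdots$, with $J_i$ large in terms of $L_i,\epsilon,C$, and with $L_{i+1}=400J_i/\eta$.

Let $c^\gamma$ be the ray from $o$ through $\gamma o$, with its stays clipped to $[0,T_0]$. Call $i$ *good* for $\gamma$ if the stays with lengths in $[L_i,L_{i+1})$ have total length at most $\epsilon\eta T_0$. At most $m_0/(\epsilon\eta)$ indices are not good.

Sort the $\gamma$ according to which indices $i\le Nm_0/(\epsilon\eta)+1$ are good. This splits $\Gamma_*^N$ into product sets whose number is bounded independently of $h$. Each has an index $i$ that is good for all its factors. Fix one such set and index. Put $L=L_i$, and choose $J\in[J_i,2J_i]$ with $T_0\in J\mathbb Z$.

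A *block* is an interval $[jJ,(j+1)J]$. It is *low* for $\gamma$ if the stays of $c^\gamma$ of length at least $L$ cover at most $\epsilon J$ of it. Let $\mathcal P_0$ be the finite set of members of $\mathcal P$ within $R_1+2$ of $o$. The *type* of $\gamma$ records:

- its low blocks;
- the list of its stays of length at least $J$, with endpoints rounded down to $J\mathbb Z$;
- for each listed stay, at $P$ say, the label $P$ if $P\in\mathcal P_0$, and the label $\gamma^{-1}P$ if $\gamma^{-1}P\in\mathcal P_0$.

The stays split into $m_0$ families of disjoint intervals. Each family is encoded by its sets of rounded left and right endpoints. The labels have polynomially many possibilities in $T$. Hence there are at most
$$C^{T/J}\tag{6.1}$$
sequences of $N$ types. From now on $\mathcal E$ is the product set of one such sequence.

If no geodesic is admissible, Lemma 7 gives $\mathsf T(\mathcal E)=O(h^\infty)$. Otherwise fix one, and clip its stays to $[0,KT]$. Those of length at least $100J/\eta$ are the *long stays*. For a long stay $[a,b]$ of length $\ell$, the *trimmed halves* are
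$$[a+\eta\ell,\ a+(\tfrac12-\eta)\ell]\quad\text{and}\quad[b-(\tfrac12-\eta)\ell,\ b-\eta\ell].$$
Let $F$ and $S$ be the unions of the trimmed first and second halves. Let $\mathcal L\subset[0,KT]$ be the union of the low blocks of all $N$ steps. Let $\mathrm{ht}(t)$ be the maximum of $0$ and the numbers $\min(t-a,b-t)$ over long stays.

**Lemma 8.**

*(a) For each long stay, every admissible geodesic has a clipped stay with the same endpoints up to $5J$. If a junction $kT_0$ is at least $10J$ inside it, the corresponding subspace $(\gamma_0\cdots\gamma_k)^{-1}P$ is the same for all these geodesics.*

*(b) In a low block, every admissible geodesic has height at most $L+C$ outside a set of measure $2\epsilon J$.*

*(c) $|[0,KT]\setminus(F\cup S\cup\mathcal L)|=O(\eta KT)$.*

*Proof.* During step $k$, an admissible geodesic is within $C$ of a translate of $c^{\gamma_k}$. So Lemma 5(a) applies, with errors $C\ll J$.

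(a) A stay at $P$ appears in the list of every step that it meets in length at least $2J$. The labels of these entries match at the junctions. For a second admissible geodesic, the same entries therefore describe a single subspace $P'$. Its stay contains the original one shortened by $4J$ at each end. The same argument in reverse returns to $P$, which proves (a).

(b) Suppose the height exceeds $L+C$ at a time farther than $L+C$ from the junctions. Then that time lies in a stay of $c^{\gamma_k}$ of length at least $L$.

(c) In one step, consider the non-low blocks that meet no stay of length at least $L_{i+1}$. Their total length is at most $\eta T_0$, since $i$ is good. The other non-low blocks lie in long stays, apart from $O(\eta T_0/J)$ end blocks. Trimming removes $O(\eta KT)$ in total. ∎

### Case 0: some long stay has length at least $(2+\eta)T$

Cut near its midpoint, with $p=p'=(1+\eta/3)T$. By Lemma 8(a), there is a single $P$ at which all $c_x$, $x\in X$, and all $c'_y$, $y\in Y$, stay during $[-p,p]$.

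Take a unit vector $gv\in P^\perp$. Then $|v_0|,|v_2|\le2e^{-p}$ and $|v_1|\asymp1$. Hence $|z\cdot\bar v_1|\le Ce^{-p}$ on $X$ and $|w\cdot\bar v_1|\le Ce^{-p}$ on $Y$. By (3.2), $\|\mathsf T(\mathcal E)\|\le Ce^{-\eta T/3}$.

From now on all long stays are shorter than $(2+\eta)T$. We use only times at least $3T$ from the ends of $[0,KT]$, so clipping plays no role.

### Covering numbers

Let $t\le t'\le t''$. Consider the part of $\mathcal X$ that lies in a Cygan ball of radius $e^{-t}$ and over a horizontal cube of side $e^{-t''}$. Let $\mathcal N(t,t';t'')$ be the largest number of Cygan balls of radius $e^{-t'}$ needed to cover such a part.

**Lemma 9.** *If a long stay $[a,b]$ satisfies*
$$a+10J\le t\le t'\le\tfrac12(a+\min(b,t''))-10J,\tag{6.2}$$
*then $\mathcal N(t,t';t'')\le C$. In general,*
$$\log\mathcal N(t,t';t'')\le2|[t,t']\setminus F|+O(\mathrm{ht}(t'')+J)+\eta(t'-t).\tag{6.3}$$
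*The time-reversed statements hold for $\mathcal Y$ and $S$.*

*Proof.* Assume (6.2). By (4.1), the points $c_x(t)$ lie in a set of bounded diameter. So at most $C$ subspaces $P$ realize the given stay. For each of them, (4.3) bounds the diameter of the corresponding set of $x$ by $Ce^{-t'}$.

In general, cut $[t,t']$ into pieces of length $J$ and one shorter piece. A piece of length $\ell$ multiplies the covering number by at most $Ce^{2\ell}$, since only the vertical direction needs subdividing.

A piece meeting the trimmed first half of $[a,b]$ satisfies (6.2), unless $b>t''$ and the piece meets
$$[\tfrac12(a+t'')-10J,\ \min(t'',\tfrac12(a+b))].$$
This interval has length at most $\mathrm{ht}(t'')+10J$, and at most $m_0$ stays contain $t''$. Multiply the bounds and use $\log C\le\eta J$. ∎

## 7. Case A: many paired times

Suppose that
$$\big|\{t\in[5T,(K-5)T]:\ t\in F\cup\mathcal L,\ \ t-T\in S\cup\mathcal L\}\big|\ge T/K.\tag{7.1}$$
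For $t$ in this set, put $H=0$ if $t\in\mathcal L$. Otherwise put $H=t-a$, where $t$ lies in the trimmed first half of $[a,b]$. Similarly put $H'=0$ or $H'=b'-(t-T)$, using a long stay $[a',b']$. Then $H,H'\le(1-\eta)T$.

### Case A1: $H+H'\ge(1-\eta^3)T$ for some $t$

Here $H,H'\ge\eta T/2$. Trimming then gives
$$b\ge a+2H+2\eta^2T,\qquad a'\le b'-2H'-2\eta^2T.$$
Also $b'-a=H+H'-T\ge-\eta^3T$. Cut within $T_0$ of $(a+b')/2$. With this junction as origin, take
$$p=a+2H+\eta^2T,\qquad p'=-b'+2H'+\eta^2T.$$
Then $p+p'=T+H+H'+2\eta^2T$ and $p=(T+3H-H')/2+O(\eta^2T)$, and symmetrically for $p'$. So Lemma 7 applies.

The subspaces realizing the two stays are within $O(\eta^3T)$ of $o$. By (3.1), at cost $e^{O(\eta^3T)}$ we may fix one for $X$ and one for $Y$. In (4.4) we then have $|v_1|\le e^{O(\eta^3T)}$ and $|\kappa|=e^{a+O(J)}$. The term $\kappa|z|^2$ is at most $e^{-p}$, because
$$a+2(p'-2T+T_0)+p=2H'-2T+3\eta^2T+2T_0\le-\eta T.$$
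Therefore the two thickened sets satisfy conditions of the form
$$|z\cdot\bar v_1+i\kappa s-c|\le e^{-p+O(\eta^3T)},\qquad|w\cdot\bar v_1'+i\kappa'r-c'|\le e^{-p'+O(\eta^3T)},$$
where $|\kappa'|=e^{-b'+O(J)}$.

Multiply these expressions by unit complex numbers $\alpha,\alpha'$ and take real parts. We obtain two slabs whose normal vectors have inner product
$$\mathfrak b(\alpha,\alpha')=\operatorname{Re}(\alpha\bar\alpha'\,v_1'\cdot\bar v_1)+\operatorname{Re}(i\alpha\kappa)\operatorname{Re}(i\alpha'\kappa').$$
Choose $\alpha,\alpha'$ with $i\alpha\kappa>0$ and $i\alpha'\kappa'>0$. Then $\mathfrak b(\alpha,\alpha')-\mathfrak b(i\alpha,i\alpha')=|\kappa\kappa'|$. So one of these two choices has $|\mathfrak b|\ge|\kappa\kappa'|/2$. By (3.2),
$$\|\mathsf T(\mathcal E)\|^2\le e^{2T-p-p'+b'-a+O(\eta^3T)}=e^{-2\eta^2T+O(\eta^3T)}.$$

### Case A2: $H+H'<(1-\eta^3)T$ for all $t$

Choose one $t$ in each block that meets the set in (7.1) in positive measure. By pigeonholing, there are at least $T/(CJ)$ blocks over which each of $t,H,H'$ varies by at most $T_0$. Now let $H,H'$ denote the maxima over these blocks. Then $H+H'\le T-20T_0$, and by symmetry we may assume $H\ge H'$.

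Put $u=T/2+3T_0$, and cut so that the chosen blocks lie in $[T-u,u]$. Put
$$q=\max(T,\ T/2+H+5T_0),\qquad q'=2T-q\ge T/2+H'+5T_0.$$
Apply Lemma 7 with $p=\max(q,2u)$ and $p'=2u$. Then apply Lemma 3(a), with horizontal thicknesses $e^{-q},e^{-q'}$ and vertical thickness $e^{-2u}$. It remains to bound $\|X^1_{e^{-2u}}|Y^1_{e^{-2u}}\|$. Here $X^1,Y^1\subset\mathbb R$ are the vertical projections of the parts of $X,Y$ over cubes of sides $e^{-q},e^{-q'}$.

On these parts the errors in (4.2) are at most $Ce^{p'-2T+T_0-q}$ and $Ce^{p-2T+T_0-q'}$. Both are $o(e^{-2u})$, since $q\le(3-\eta)T/2$.

Fix a chosen block $[t_*,t_*+J]$. Put $R=e^{-2t_*}$, $r=Re^{-2J}$ and $m=\lfloor2J\rfloor$. We check that $X^1_r$ satisfies the hypothesis of Lemma 4, with $3\epsilon$ in place of $\epsilon$ and with $\nu$ independent of $J$.

*The block meets a trimmed first half.* Then (6.2) holds with $t''=q$. So every interval of length $R$ meets $X^1_r$ in a set covered by $C$ intervals of length $Cr$. This gives $(1/C)$-holes at all but $C$ scales.

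*The block is low.* Let $(z,s)$ be a point projecting to $s\in X^1$. Recenter at this point and at any time $t$ in the block where its height is at most $L+C$. The horizontal cube now has size $o(1)$. All points of $\mathcal X$ are within $o(1)$ of the limit set. By Lemma 5(c), $X^1$ misses an interval of length $\nu^2e^{-2t}/2$ within $2\nu^{-1}e^{-2t}$ of $s$. By Lemma 8(b), this gives holes of fixed relative size in $X^1_r$ at all but $3\epsilon m$ scales, once $J$ is large.

The block translated by $-T$ gives the same conclusion for $Y^1_{h/R}$, at scales from $h/R$ to $h/r$. Lemmas 4 and 3(b) now give
$$\|\mathsf T(\mathcal E)\|\le C(C\sqrt\epsilon)^{T/(CJ)}+O(h^\infty).$$
We fix $\epsilon$ so small that this bound, multiplied by (6.1), is at most $Ce^{-T/J}$.

## 8. Case B: periodic patterns

Suppose (7.1) fails.

### Step 1: matching the stays

Put $G=S\cup\mathcal L$. By Lemma 8(c), outside a set of measure $O(T/K)$,
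$$t-T\in G\ \Longrightarrow\ t\notin F\cup\mathcal L\ \Longrightarrow\ t\in G.$$
The integral of $1_G(t)-1_G(t-T)$ over $[5T,(K-5)T]$ telescopes to at most $T$. So on some window of length $40T$, this difference vanishes outside measure $O(T/K)$. Shift that window to $[-20T,20T]$.

It follows that there is a $T$-periodic set $\mathcal D$, of measure at most $\delta^2T$ per period, such that within the window and outside $\mathcal D$:

- each time lies in exactly one of $F$ and $S$, and this alternative is $T$-periodic;
- first halves of long stays lie in $F$, and second halves lie in $S$.

For the second property, we include the trimmed-off parts in $\mathcal D$. In particular, for intervals $I\subset[-5T,5T]$,
$$|I\setminus F|+|(I-T)\setminus S|\le|I|+O(\delta T).\tag{8.1}$$

Call an interval $I$ *matched* if for every $|j|\le5$:

- some long stay has the same endpoints as $I+jT$, up to $O(\delta|I|)$;
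- $\mathrm{ht}=O(\delta|I|)$ at both endpoints of $I+jT$.

Comparing $j=0$ and $j=1$ shows that $|I|\le(1+O(\delta))T$.

**Lemma 10.** *Matched intervals of length at least $100J/\eta$ cover all but $O(\delta T)$ of $[0,T]$.*

*Proof.* By the maximal inequality, all $t\in[0,T]$ outside measure $O(\delta T)$ have the following property: $t\notin\mathcal D$, and $\mathcal D$ has density at most $\delta$ in every interval containing $t$. Fix such a $t$. Let $\mathcal I_j$ be the family of long stays translated by $-jT$. Let $I$ be the longest member of $\bigcup_{|j|\le5}\mathcal I_j$ containing $t$.

Let $I'$ be any member meeting $I$. The points of $I\cap I'$ between the two midpoints lie in $\mathcal D$. Their measure is at least the smaller of $|I\cap I'|/2$ and the distance between the midpoints. So either $|I\cap I'|\le2\delta|I|$, or the midpoints are within $\delta|I|$. In the latter case call $I'$ *concentric*. Maximality of $I$ then gives $|I'|\le(1+2\delta)|I|$. In both cases $I'$ contributes height at most $2\delta|I|$ at the endpoints of $I$.

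Now fix $j$. The nonconcentric members of $\mathcal I_j$ that contain an endpoint or the midpoint of $I$ cover $O(\delta|I|)$ of $I$. Every other nonconcentric member meeting $I$ lies in one half of $I$, so half of its length lies in $\mathcal D$. These members have total length at most $2m_0\delta|I|$. The rest of $I\setminus\mathcal D$ is covered by concentric members of $\mathcal I_j$. The longest of them therefore has length at least $(1-O(\delta))|I|$. ∎

If one of these matched intervals has length at least $T/100$, select it alone. Otherwise select a disjoint family of those meeting $[0,T/20]$, of total length at least $T/100$. Its convex hull has length at most $0.07T$.

Write the selected intervals in order as $I_j=[a_j,b_j]$, $1\le j\le l$. Put
$$\ell_j=b_j-a_j,\qquad t_j=a_j+\tfrac34\ell_j,\qquad I_*=[a_1,b_l].$$
Note that $lJ=O(\eta T)$. Move the time origin to a junction such that $I_*$ is centered at $T$, up to $T_0$. The intervals $I_j-2T$ play the symmetric role in the past.

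We distinguish two situations.

- *Short:* $|I_*|\le(0.6-\delta)T$. Put $u=0.7T$, so that $u\le a_1$.
- *Long:* otherwise. Then $l=1$. Put $u=\max(T/2,\ T-|I_*|/2)$, so that $u=a_1+O(\delta T)$.

### Step 2: pruning, in the short situation only

Put $\Xi=2|[u,a_l]\setminus F|$. Let $k$ be the index of the junction at time $T/5$, and put
$$q=t_l-T/5\in[0.79T,0.96T],\qquad u_1=a_l-T/5\in[0.5T,0.84T].$$
Thus $u_1\le q$. Call $\zeta\in E_k$ *poor* if the set
$$\{\zeta'\in E_k:\ |\zeta-\zeta'|\le Ce^{-q},\ |\langle\zeta,\zeta'\rangle|\le Ce^{-T}\}\tag{8.2}$$
can be covered by at most $e^{\Xi-\sqrt\delta T}$ visual balls of radius $e^{-u_1}$. Otherwise call $\zeta$ *rich*.

Multiply $\mathsf T_N\cdots\mathsf T_{k+1}$ on the right by $\Pi^+$ of the $C\varsigma$-neighborhood of the rich points, and by the complementary projection. This splits it into two bounded operators, carried by the rich and the poor points respectively.

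For the poor part, cut at this junction with $p=2u_1$ and $p'=2T-q$. Then $2T\le p+p'\le2.84T$, so Lemma 7 applies. Use Lemma 3(a) with horizontal and vertical thicknesses $(e^{-q},e^{-2u_1})$ for $X$, and $(e^{q-2T},e^{-T})$ for $Y$.

The localized set $X$ lies in a box with sides $(e^{-q},e^{-T})$. The error in (4.2) is at most $Ce^{-2q+T_0}$. So this set lies in (8.2) for a poor $\zeta$. Its thickened vertical projection has measure at most
$$Ce^{\Xi-\sqrt\delta T}e^{-2u_1+T_0}.$$

The localized set $Y$ lies in a box with sides $(e^{q-2T},e^{2u_1-2T})$. The error in (4.2) is at most $e^{-T}$. In the time coordinate of Step 1, apply the reversed form of (6.3) to $[u-T,a_l-T]$, with horizontal time $b_l-2T$. This is allowed because $t_l\le b_l$, and the height at that time is $O(\delta T)$. The thickened vertical projection has measure at most
$$e^{2|[u-T,a_l-T]\setminus S|+O(\delta T)}e^{-T}.$$

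Use the one-dimensional volume bound, (8.1), and $2(a_l-u)=2u_1-T$. The poor contribution has squared norm at most $e^{-\sqrt\delta T+O(\delta T)}$.

Prune the past in the same way at time $-T/5$. The previous pruning does not interfere, since by (5.2) it only shrinks the carrying sets. We keep the term in which both sides are rich.

### Step 3: reduction to the horizontal variables

In both situations, cut at time $0$ with $p=p'=1.41T$. Then $|x|,|y|\le e^{-0.58T}$. Apply Lemma 3(a) with vertical thickness $e^{-2u}$ on both sides, and horizontal thicknesses
$$r_*=e^{-t_l},\qquad r_*'=he^{a_1+\ell_1/4}.$$
This localizes $X$ to a box with sides $(e^{-a_1-\ell_1/4},e^{-2(T-u)})$. In both situations
$$u\le a_1+\ell_1/4,\qquad2u\le0.58T+a_1+\ell_1/4.$$
So the error in (4.2) is at most $Ce^{-2u}$. The same holds for $Y$.

Apply (6.3) with horizontal time $\max(u,a_1)$, where the height is $O(\delta T)$. The localized $X$ is covered by $e^{2|[T-u,u]\setminus F|+O(\delta T)}$ Cygan balls of radius $e^{-u}$. Each resulting piece has vertical extent at most $Ce^{-2u}$. Treat $Y$ symmetrically.

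By (8.1) there are at most $e^{4u-2T+O(\delta T)}$ pairs of pieces. For each pair, the vertical variable contributes at most $Ce^{2T-4u}$ to the squared norm. By (3.1), the term we kept has norm at most
$$e^{O(\delta T)}\sup\|Z_{r_*}|Z'_{r_*'}\|+O(h^\infty).\tag{8.3}$$
Here $Z,Z'\subset\mathbb C^{n-1}$ are the horizontal projections of single pieces.

### Step 4: domination by spheres

Consider the part of $\mathcal X$ in a Cygan ball of radius $e^{-a_j}$. By (4.1), the subspaces realizing the stay matched to $I_j$ all meet one ball of radius $O(\delta\ell_j)$ in $\mathbb X$. By (Q1) and Lemma 5(b), the horizontal projection of this part lies within $e^{-t_j}$ of $e^{O(\delta\ell_j)}$ spheres. These spheres have radii $e^{-a_j+O(\delta\ell_j)}$. Call the $Ce^{-t_j}$-neighborhood of such a sphere a *$j$-shell*.

**Claim.** *The set $Z_{r_*}$ is covered by $C$ translates of each of at most $2^l$ sets $Z^{\mathcal A}$. These are indexed by sets $\mathcal A\subset\{1,\dots,l\}$ with*
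$$\sum_{j\notin\mathcal A}\ell_j\le3\delta^{1/4}T.\tag{8.4}$$
*For $j\in\mathcal A$, on every cube of side $e^{-a_j}$ we have*
$$1_{Z^{\mathcal A}}\le\sum_ic_i1_{\Sigma_i},\qquad c_i\ge0,\quad\sum_i c_i\le e^{2\delta^{1/4}\ell_j},\tag{8.5}$$
*where the $\Sigma_i$ are $j$-shells.*

*Proof.* In the long situation, take $\mathcal A=\{1\}$. A Cygan ball of radius $e^{-u}$ is covered by $e^{O(\delta T)}$ balls of radius $e^{-a_1}$, so the claim is immediate.

In the short situation, (5.2) shows that each $x\in X$ has $g\xi(x)=\gamma\zeta$, where $\zeta$ is rich and $\gamma o$ is within $C$ of $c_x(T/5)$. The image of (8.2) under $\gamma$ lies in $\mathcal X$. Indeed, the corresponding geodesics follow $c_x$ until time $T/5$ and then follow admissible words. The margin in $R_1$ was chosen for this.

Recenter at $(x,T/5)$ and apply $\gamma^{-1}$. The new frame lies in a fixed compact set. Comparing metrics there, we find that covering
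$$\{x'\in\mathcal X:\ |z'-z|\le Ce^{-t_l},\ d_H(x,x')\le Ce^{-u}\}\tag{8.6}$$
requires at least $C^{-1}e^{\Xi-\sqrt\delta T}$ Cygan balls of radius $e^{-a_l}$.

Let $\mathcal B$ be a Cygan ball of radius $Ce^{-u}$ that contains (8.6) for every $x$ in our piece. Let $Q_t(z)$ be the dyadic cube containing $z$ with side in $(e^{-t}/2,e^{-t}]$. For each cube $Q_{a_j}(z)$, fix a minimal cover of the part of $\mathcal X\cap\mathcal B$ over it by Cygan balls of radius $e^{-a_j}$. Let $n_j(z)$ be the number of these balls. Let $n_j'(z)$ be the number of them that meet $\mathcal X\cap\mathcal B$ over $Q_{t_j}(z)$.

By the bound on (8.6), $Z_{r_*}$ is covered by $C$ translates of
$$Z^*=\{z:n_l'(z)\ge e^{\Xi-2\sqrt\delta T}\}.$$
We also have
$$n_1\le C\mathcal N(u,a_1;a_1),\qquad n_{j+1}\le n_j'\,\mathcal N(a_j,a_{j+1};a_{j+1}).$$
Since $\mathrm{ht}(a_j)=O(\delta\ell_j)$, (6.3) bounds the product of these $\mathcal N$'s by $e^{\Xi+O(\delta T)}$. Hence on $Z^*$,
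$$\prod_j n_j'/n_j\ge e^{-3\sqrt\delta T}.$$

Partition $Z^*$ according to the set $\mathcal A=\{j:n_j'/n_j\ge e^{-\delta^{1/4}\ell_j}\}$. All the ratios are at most $1$, so (8.4) follows. For $j\in\mathcal A$, a point of $Z^{\mathcal A}$ is within $Ce^{-t_j}$ of the horizontal projection of $\mathcal X\cap(\text{ball})$ for a fraction at least $e^{-\delta^{1/4}\ell_j}$ of the $n_j$ balls. Averaging over the balls gives (8.5). ∎

The reversed claim holds for $Z'$, with index sets $\mathcal A'$. There the spheres have radii $he^{b_j+O(\delta\ell_j)}$, and the shells have thickness $Che^{a_j+\ell_j/4}$.

### Step 5: the gain from curvature

Fix $j\in\mathcal A\cap\mathcal A'$, and write $a=a_j$, $\ell=\ell_j$. Put
$$R=e^{-a-\ell/4},\qquad r=e^{-a-5\ell/8}.$$
We estimate $\|(Z^{\mathcal A})_r\,|\,(Z'^{\mathcal A'})_{h/R}\|$. Localize by Lemma 3(a). The inequality (8.5) persists when all the sets in it are thickened equally. So by (3.1), at cost $e^{O(\delta^{1/4}\ell)}$, each set may be replaced by a single thickened shell.

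On the frequency side we have a piece of diameter $Ch/r$ of a sphere of radius $he^{a+\ell+O(\delta\ell)}$, thickened by $Ch/R$. Since
$$\frac{(h/r)^2}{he^{a+\ell}}=\frac hR,$$
this piece lies in a slab of width $(h/R)e^{O(\delta\ell)}$.

On the other side we have the $Cr$-neighborhood of a sphere of radius $e^{-a+O(\delta\ell)}$. Every line meets it in length at most
$$\sqrt{re^{-a}}\,e^{O(\delta\ell)}=e^{-a-5\ell/16+O(\delta\ell)}.$$
By (3.2), the squared norm for one pair of shells is at most $e^{-\ell/16+O(\delta\ell)}$.

Thus each $j\in\mathcal A\cap\mathcal A'$ contributes a factor at most $e^{-\ell_j/40}$ in Lemma 3(b), constants included. By (8.4), these $\ell_j$ sum to at least $T/200$. Therefore
$$\|Z_{r_*}|Z'_{r_*'}\|\le C4^le^{-T/8000}.$$
Together with (8.3) and Step 2, this gives $\|\mathsf T(\mathcal E)\|\le e^{-\delta T}$ in Case B.

**End of the proof of Proposition 6.** In Cases 0, A1 and B we have $\|\mathsf T(\mathcal E)\|\le e^{-\eta^3T}$. For large $J$, the count (6.1) is at most $e^{\eta^3T/2}$. The terms of Case A2 sum to at most $Ce^{-T/J}$. Only finitely many indices $i$ occur, so $J$ is bounded independently of $h$. Summing gives $O(h^{\beta_0})$ for some $\beta_0>0$. ∎

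## 9. Proof of the theorems

**Theorem 1.** Fix cutoffs $\chi_0,\dots,\chi_N$ as in Proposition 6. Choose $\chi_N=1$ near the convex core. Choose $\chi_{k-1}=1$ on a metric neighborhood of the core that contains $\operatorname{supp}\chi_k$ in its interior. These cutoffs do not depend on $\chi$. In (Q4), take $M_0$ to contain their supports and that of $\chi$.

Let $\lambda=h^{-1}+i\nu$ with $|\nu|\le1/8$, and put $\nu_-=\max(0,-\nu)$. Let $u\in\mathcal H_1$ and $f=h^{-2}\mathbf Pu$. Define
$$\tilde\omega(\mu)=\frac{\omega(\mu)-\omega(\lambda)}{\mu^2-\lambda^2}.$$
We have $|\omega(\lambda)|\asymp e^{\nu T_0}$. The spectral theorem gives $\|U_M\|\le C$ and
$$\|\tilde\omega(D_M)\|_{H_h^{-1}\to L^2}\le ChT\max(1,e^{\nu T_0}).$$
Moreover,
$$\omega(\lambda)\chi_ku=\chi_kU_M\chi_{k-1}u-\chi_k\tilde\omega(D_M)\big(\chi_{k-1}f-[\Delta,\chi_{k-1}]u\big).\tag{9.1}$$

Along a backward trapped geodesic, the distance to the core is convex and bounded in the past. It is therefore strictly increasing wherever it is positive. So we can split
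$$h[\Delta,\chi_{k-1}]=A_{\rm out}+A_{\rm in}$$
with two properties. The operator $A_{\rm out}$ is compactly microlocalized near the unit cosphere bundle, on covectors whose forward geodesics stay away from $\operatorname{supp}\chi_k$. The operator $A_{\rm in}$ is microlocalized away from the backward trapped unit covectors.

By ellipticity, the first estimate in (2.1) bounds $\|A_{\rm in}u\|_{H_h^{-1}}$. For the other part, use
$$\frac{e^{-it\mu}-e^{-it\lambda}}{\mu-\lambda}=-i\int_0^te^{-is\mu}e^{-i(t-s)\lambda}ds.$$
Modulo $O(h^\infty)$, this writes $\tilde\omega(D_M)A_{\rm out}$ as a polynomially bounded superposition of forward wave propagators, for times $0\le s\le T_0+1$. These act on operators microlocalized in $\mathrm{WF}_h(A_{\rm out})$. Egorov's theorem up to a small multiple of $\log(1/h)$ [Z, §11.4] gives $\chi_k\tilde\omega(D_M)A_{\rm out}=O(h^\infty)$.

Hence (9.1) yields
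$$\|\chi_ku-\omega(\lambda)^{-1}\chi_kU_M\chi_{k-1}u\|\le Ch^{-1}Te^{\nu_-T_0}\|\mathbf Pu\|_{\mathcal H_2}+O(h^\infty)\|u\|_{\mathcal H_1}.$$
Iterate this $N$ times. Then use Proposition 6 and the second estimate in (2.1), with $A_2=\chi_N$. With $A=NT_0/(2T)$ we obtain
$$\|u\|_{\mathcal H_1}\le Ch^{-A\nu_-}\Big(h^{-1}\log(1/h)\,\|\mathbf Pu\|_{\mathcal H_2}+h^{\beta_0}\|u\|_{\mathcal H_1}\Big).$$
For $\nu_-\le\beta:=\min(1/8,\beta_0/(2A))$, the last term is absorbed. The operator $\mathbf P$ has index zero, so it is invertible, with inverse of norm at most $Ch^{-1-A\nu_-}\log(1/h)$. In particular $\lambda$ is not a pole of $R$.

An elliptic parametrix for frequencies away from the unit cosphere bundle reduces compactly supported $L^2$ data to $H_h^s$ data. So (Q4) gives the stated $L^2$ bound. The range $\operatorname{Im}\lambda\ge1/8$ follows from the spectral theorem, and negative $\operatorname{Re}\lambda$ follows by complex conjugation. ∎

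**Theorem 2.** Here $\mathcal P=\varnothing$. There are no stays, every block is low, and there is only one type. Keep $T_0=\eta^4T$, but take $N=\eta^{-4}+10$.

Cut at the middle junction and run Case A2 with $H=H'=0$ and $q=q'=T$, using all blocks in $[T/2-3T_0,\,T/2+3T_0]$. The total length of the word enters only through the distance from $\mathcal X$ to the limit set. That distance is at most $Ce^{-T/2-5T_0}$, which is $o(e^{-t})$ for $t$ in these blocks. The same holds for $\mathcal Y$.

So Proposition 6 holds with this $N$. The proof above then gives $A=\frac12+5\eta^4$, and $\eta$ can be taken arbitrarily small. ∎
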